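\documentclass[a4paper,12pt]{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\DeclareMathSymbol{\Be}{\mathalpha}{cyr}{"42}
\def\A{{\bf A}_k}
\def\G{{\bf G}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\P{{\bf P}}
\def\O{{\cal O}}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\ov{\overline}
\def\Br{{\rm Br}}
\def\Pic{{\rm Pic}}
\def\Hom{{\rm Hom}}
\def\inv{{\rm inv}}
\def\nil{{\rm nil}}
\def\sol{{\rm sol}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{applem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title{Descent theory with the full Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the largest subset of the Brauer--Manin set that
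satisfies the descent formula for all torsors under connected algebraic
groups over a number field. It is cut out by $p$-primary Brauer classes on
\'etale $p$-covers. A solvable variant satisfies the formula for all groups
of multiplicative type and all extended types. The Brauer--Manin set itself
does not satisfy it, even for $\G_m$-torsors over projective threefolds.
\end{abstract}

Let $k$ be a number field and let $X$ be a variety over $k$. All our
varieties are smooth, separated and geometrically integral. The main theorem
of descent is due to Colliot-Th\'el\`ene and Sansuc \cite{CTS}, Skorobogatov
\cite{S99} and, for arbitrary $X$, Harari and Skorobogatov \cite{HS}. It
says that
\begin{equation}\label{classical}
X(\A)^{\Br_\lambda}=\bigcup_Y f(Y(\A)),
\end{equation}
where $f:Y\to X$ runs over the torsors of a given extended type $\lambda$
under a group of multiplicative type.

This formula imposes no condition on the lifted point. To use what is known
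about the arithmetic of $Y$, or to descend a second time, one wants that
point to lie in the Brauer--Manin set of $Y$. For finite groups this cannot
always be arranged \cite{S99}. For a torsor $Y\to X$ under a connected
group, with twists $f':Y'\to X$, several results approach the formula
\begin{equation}\label{hope}
X(\A)^{\Br}=\bigcup_{Y'} f'(Y'(\A)^{\Br}).
\end{equation}
For tori, Wei \cite{Wei} and Cao, Demarche and Xu \cite{CDX} proved it with
the algebraic Brauer group on both sides. For connected linear groups, Cao
\cite[\S5]{Cao1} proved it with $\Br(Y')$ replaced by its invariant
subgroup. Harpaz and Wittenberg \cite{HW} and Linh \cite{Linh} treated the
unramified Brauer group of rationally connected varieties. The closest result
to ours is that of Cao \cite[Thm.~1.1]{Cao2}, which reaches the whole of
$\Br(Y')$: for linear groups, (\ref{hope}) holds if both Brauer--Manin sets
are replaced by the smaller \'etale Brauer--Manin sets.

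We show that (\ref{hope}) is false, and we find the least change that makes
it true. Let $X(\A)^\nil$ be the set of adelic points which, for every prime
$p$, lift to the \'etale $p$-covers of $X$ orthogonally to the $p$-primary
part of their Brauer groups (Definition \ref{def}). Our main result is that
\begin{equation}\label{main}
X(\A)^{\nil}=\bigcup_{Y'} f'(Y'(\A)^{\nil})
\end{equation}
for every torsor under a connected algebraic group, and that no larger system
of subsets of the Brauer--Manin sets has this property. The group need not be
linear, and nothing is assumed about Tate--Shafarevich groups.

\smallskip

Section \ref{one} contains the definitions and some compactness arguments.
Section \ref{two} adapts Cao's invariant classes so that different primes can
be treated on different covers. In Section \ref{three} we prove (\ref{main})
and the corresponding refinement of (\ref{classical}), see Theorem
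\ref{descent}.

In Section \ref{four} we prove that (\ref{main}) is optimal, and that
$X(\A)^\nil$ is the limit of iterated descent under connected linear groups
(Theorem \ref{optimal}). So towers of torsors under connected groups detect
all finite nilpotent covers. A vanishing lemma needed there is proved in the
Appendix.

In Section \ref{five} we construct, over every number field, a projective
threefold which has no Brauer--Manin obstruction although its punctured affine
cone has one (Theorem \ref{examples}). The same construction shows that no
fixed number of iterations of connected descent suffices. By contrast, when
all linear groups are allowed, iteration gives nothing new on
quasi-projective varieties \cite[Thm.~1.2]{Cao2}.

\section{The nilpotent Brauer--Manin set}\label{one}

Let $\Ga={\rm Gal}(\bar k/k)$, let $\Ga_v$ be a decomposition group at a
place $v$, and put $\ov X=X\times_k\bar k$. Let $\mu$ be the module of all
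roots of unity. We write $\langle x,\alpha\rangle=\sum_v\inv_v\,\alpha(x_v)$
for $x\in X(\A)$ and $\alpha\in\Br(X)$. We do the same for $\alpha$ in
$H^2(X,\mu)$, a group which maps onto $\Br(X)$. A cohomology class is
\emph{constant} if it comes from $k$. For an abelian group $A$, the
\emph{$m$-primary} subgroup $A\{m\}$ consists of the elements killed by a
power of $m$.

Torsors over $X$ are right torsors. The twist of a $G$-torsor $Y$ by a left
$k$-torsor $P$ is $Y^P=Y\times^GP$. It is a torsor under an inner form $G^P$
of $G$. We write $yg$ for the image of $(y,g)\in Y\times P$.

We use descent theory in the following form
\cite[Prop.~1.1, Prop.~3.1, Thm.~3.5, Cor.~3.6]{HS}. Here $KD'(X)$ is the
complex $[\bar k(X)^*/\bar k^*\to{\rm Div}(\ov X)]$ in degrees $-1$ and $0$.

\begin{theo}[Harari--Skorobogatov]\label{HS}
Let $S$ be a $k$-group of multiplicative type, and let
$\lambda:\widehat S\to KD'(X)$ be a morphism in the derived category of
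$\Ga$-modules.

{\rm (a)} A point of $X(\A)$ lifts to a torsor of extended type $\lambda$ if
and only if it is orthogonal to the inverse image $\Br_\lambda(X)$ of
$\lambda_*H^1(k,\widehat S)$ under the map $\Br_1(X)\to H^1(k,KD'(X))$, whose
kernel consists of the constant classes.

{\rm (b)} If $X(\A)^\Br\neq\emptyset$, then $H^2(k,S)\to H^2(X,S)$ is
injective.
\end{theo}

Torsors of the same extended type are twists of each other. For finite $S$
an extended type is just an element of $H^1(\ov X,S)^\Ga$, because
$\bar k[X]^*/\bar k^*$ is torsion free.

For a profinite group $\pi$ put $\pi_{m,0}=\pi$, and let $\pi_{m,n+1}$ be the
closed subgroup generated by the commutators and $m$-th powers in
$\pi_{m,n}$. The group $\pi=\pi_1(\ov X)$ is topologically finitely
generated, so $\pi_{m,n}$ defines a finite Galois cover
$\ov X_{m,n}\to\ov X$. A \emph{model} of $\ov X_{m,n}$ is a finite \'etale
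cover $Z\to X$ with $\ov Z\simeq\ov X_{m,n}$ over $\ov X$. Models correspond
to conjugacy classes of sections of $\pi_1(X)/\pi_{m,n}\to\Ga$.

\begin{defi}\label{def}
Let $X(\A)^{m,n}$ be the set of $x\in X(\A)$ which lift, on some model $Z$ of
$\ov X_{m,n}$, to an adelic point orthogonal to $\Br(Z)[m]$. For a set of
primes $\Sigma$, let $X(\A)^\Sigma$ be the intersection of these sets over
all $n$ and all $m$ with prime factors in $\Sigma$. Put
$$X(\A)^{\nil}=\bigcap_pX(\A)^{\{p\}},\qquad
X(\A)^{\sol}=\bigcap_{m,n}X(\A)^{m,n}.$$
Finally, let $X(\A)^{\nil,n}$ be the intersection of the sets $X(\A)^{m,n}$
over all prime powers $m$.
\end{defi}

The description of models by sections shows that $X(\A)^{m,n}$ is functorial
in $X$, and that it shrinks when $n$ grows or $m$ is replaced by a multiple.
We have
$$X(k)\subset X(\A)^\sol\subset X(\A)^\nil=\bigcap_nX(\A)^{\nil,n}
\subset X(\A)^{\nil,0}=X(\A)^\Br.$$

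Call a subset of $X(\A)$ \emph{admissible} if it is closed, stable under the
$k$-automorphisms of $X$, and stable under moving the archimedean components
of a point along paths.

\begin{lem}\label{closed}
The set $X(\A)^{m,n}$ is admissible. A point lying in $X(\A)^{m^j,n}$ for all
$j$ lifts, on some model $Z$ of $\ov X_{m,n}$, to a point orthogonal to
$\Br(Z)\{m\}$.
\end{lem}

\begin{proof}
A model is a torsor under a finite $k$-group, and the other models are its
twists. The twists which have an adelic point over a given compact subset of
$X(\A)$ are unramified outside a fixed finite set of places. So there are
finitely many of them, and their adelic points over this subset form a compact
set. Since $X(\A)$ is locally compact and orthogonality is a closed condition,
this gives closedness and the last statement. Stability under automorphisms
is clear. Paths lift to covers, and the evaluation of a Brauer class is
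locally constant.
\end{proof}

\begin{lem}\label{compact}
Let $f:Y\to X$ be a torsor under a connected linear group $G$. Let $I$ be a
directed set, and for each twist $Y'$ let $(E_i(Y'))_{i\in I}$ be a decreasing
family of admissible subsets of $Y'(\A)$. Then each set
$\bigcup_{Y'}f'(E_i(Y'))$ is closed, and
$$\bigcap_i\bigcup_{Y'}f'(E_i(Y'))=\bigcup_{Y'}f'\Big(\bigcap_iE_i(Y')\Big).$$
\end{lem}

\begin{proof}
Let $C\subset X(\A)$ be compact. By Lang's theorem, the twists with an adelic
point over $C$ are trivial outside a fixed finite set of places. By the
finiteness theorems of Borel and Serre there are finitely many of them
\cite[\S6.4]{PR}.

Consider one such twist, say $Y$ itself. By Lang's theorem and the implicit
function theorem, $Y(\A)\to X(\A)$ is open with closed image. So some compact
set $C'\subset Y(\A)$ maps onto $C\cap f(Y(\A))$. The finiteness of class
numbers \cite[Thm.~5.1]{PR} gives $G(\A)=K\cdot G_\infty\cdot G(k)$, where
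$K$ is compact and $G_\infty$ is the identity component of
$\prod_{v|\infty}G(k_v)$. Hence $f(E)\cap C=f(E\cap C'K)$ for every admissible
set $E$. Both statements now follow from the compactness of $C'K$.
\end{proof}

\begin{lem}\label{finite}
Let $Z\to X$ be a torsor under a finite commutative $k$-group whose order $e$
has all its prime factors in $\Sigma$. Every $x\in X(\A)^\Sigma$ lifts to
$U(\A)^\Sigma$ for some geometrically integral connected component $U$ of a
twist of $Z$.
\end{lem}

\begin{proof}
Let $m$ be a multiple of $e$ with prime factors in $\Sigma$. Lift $x$ to a
point $w$ orthogonal to $\Br(W)[m]$ on a model $W$ of $\ov X_{m,n+1}$. The
pull-back of $Z$ to $W$ is geometrically trivial, hence constant. So $W$ maps
onto a component $U$ of a twist of $Z$, and $U$ is geometrically integral.
Since $\pi_1(\ov X)_{m,1}\subset\pi_1(\ov U)$, we have
$\pi_1(\ov W)\subset\pi_1(\ov U)_{m,n}$. Thus $W\to U$ factors through a model
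of $\ov U_{m,n}$, and the image of $w$ lies in $U(\A)^{m,n}$. The lifts of $x$
to all twists of $Z$ form a compact set, so one lift works for all $m$ and $n$.
\end{proof}

\section{Invariant classes on a torsor}\label{two}

Let $f:Y\to X$ be a torsor under a connected linear group $G$, and put
$M_G=H^1(\ov G,\mu)$. Translations and inner automorphisms act trivially on
$M_G$. So $M_G$ is unchanged by inner twisting, and $R^1f_*\mu$ is the
pull-back of $M_G$ to $X$.

Call $\alpha\in H^2(Y,\mu)$ \emph{invariant} if its image in $H^2(\ov Y,\mu)$
comes from $H^2(\ov X,\mu)$. This is a variant of Cao's invariant Brauer
subgroup \cite{Cao1}. The kernel of $H^1(X,M_G)\to H^1(\ov X,M_G)$ is
$H^1(k,M_G)$. Comparing the Leray spectral sequences of $f$ over $k$ and over
$\bar k$, we therefore get an exact sequence
\begin{equation}\label{leray}
H^2(X,\mu)\longrightarrow H^2(Y,\mu)_{\rm inv}
\stackrel{\rho}{\longrightarrow}H^1(k,M_G)
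\stackrel{d_Y}{\longrightarrow}H^3(X,\mu).
\end{equation}
It is functorial for $X$-morphisms between torsors under connected linear
groups.

The map $\Pic(\ov X)\to\Pic(\ov Y)$ has finite cokernel
\cite[Prop.~6.10]{San}, so it becomes surjective after tensoring with
$\Q/\Z$. By the Kummer sequence, \emph{every class in $H^2(Y,\mu)$ whose
image lies in $\Br_1(Y)$ is invariant}.

Let $y\in Y(\A)$ be such that $f(y)$ is orthogonal to $\Br(X)\{m\}$. By
(\ref{leray}) there is a character $\phi_y$ of ${\rm Ker}(d_Y)\{m\}$ with
$$\phi_y(\rho(\alpha))=\langle y,\alpha\rangle$$
for all $m$-primary invariant $\alpha$. Since $H^3(k,\mu)=0$, an adelic point
$g$ of a $k$-torsor $P$ defines in this way a character $\phi_g$ of the whole
group $H^1(k,M_G)$. The next two lemmas follow the twisting arguments of
\cite{Wei} and \cite{CDX}.

\begin{lem}\label{add}
The maps $d_Y$ and $d_{Y^P}$ have the same kernel, and
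$\phi_{yg}=\phi_y+\phi_g$ on its $m$-primary part.
\end{lem}

\begin{proof}
The product $Y\times_kP$ is an $X$-torsor under $G\times G^P$. The morphism
$c:Y\times_kP\to Y^P$ induces the diagonal map $M_G\to M_G\oplus M_G$, and the
projections to $Y$ and $X\times_kP$ induce the two inclusions. Since $d_P=0$,
functoriality gives $d_{Y^P}=d_Y$. Let $\alpha'$, $\alpha$, $\gamma$ be
$m$-primary invariant classes on $Y^P$, $Y$, $P$ with the same image under
$\rho$. Then $\rho$ kills $c^*\alpha'-{\rm pr}_1^*\alpha-{\rm pr}_2^*\gamma$,
so this class comes from $H^2(X,\mu)\{m\}$. Now evaluate it at $(y,g)$.
\end{proof}

\begin{lem}\label{onto}
Every character of $H^1(k,M_G)$ equals $\phi_g$ for some $k$-torsor $P$ under
$G$ and some $g\in P(\A)$.
\end{lem}

\begin{proof}
The groups $\Pic(P)$ and $\Pic(\ov P)$ are finite, so
$H^2(P,\mu)_{\rm inv}=\Br_1(P)$. If $P(\A)\neq\emptyset$, then $\rho$
identifies $\Br_1(P)/\Br(k)$ with $H^1(k,M_G)=\Br_1(G)/\Br(k)$. By the previous
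proof this is the usual identification, given by the action $G\times P\to P$.

Let $\Be(G)\subset\Br_1(G)/\Br(k)$ be the subgroup of locally trivial
elements. We use two known results. First, every character of $\Be(G)$ is the
Brauer--Manin character of a torsor $P$ with $P(\A)\neq\emptyset$
(\cite[Thm.~8.5]{San}, together with Chernousov's theorem for $E_8$). Second,
every character of $\Br_1(G)/\Br(k)$ that vanishes on $\Be(G)$ is given by a
point of $G(\A)$ \cite[Thm.~5.1]{Dem2}. So we can choose $P$ and $g$ for
which $\phi_g$ has the required restriction to $\Be(G)$. We then correct $g$
by some $h\in G(\A)$, using $\phi_{hg}=\phi_h+\phi_g$.
\end{proof}

\begin{prop}\label{move}
Let $m_1,\dots,m_r$ be pairwise coprime. For each $i$ let $G\to G_i$ be an
isogeny of degree prime to $m_i$, let $W_i\to Z_i$ be a $G_i$-torsor over a
variety, and let $w_i\in W_i(\A)$ be a point whose image is orthogonal to
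$\Br(Z_i)\{m_i\}$. Then there are a $k$-torsor $P$ under $G$ and a point
$g\in P(\A)$ such that each $w_ig$ is orthogonal to all $m_i$-primary
invariant classes on $W_i\times^GP$.
\end{prop}

\begin{proof}
We have $M_{G_i}\{m_i\}=M_G\{m_i\}$. So the groups
${\rm Ker}(d_{W_i})\{m_i\}$ are subgroups of $H^1(k,M_G)$, and their sum is
direct. By Lemma \ref{onto} we can choose $P$ and $g$ such that $\phi_g$
restricts to $-\phi_{w_i}$ on the $i$-th subgroup. Apply Lemma \ref{add}.
\end{proof}

The idea that any class becomes invariant on an abelian cover is due to Cao
\cite[\S3]{Cao2}. We need the following version.

\begin{lem}\label{top}
Let $h:W\to W_0$ be a $G$-equivariant morphism of varieties over $\bar k$,
where $W\to Z$ is a $G$-torsor. Suppose that
$\pi_1(W)\to\pi_1(W_0)^{\rm ab}/m$ is zero. Then $h^*\beta$ comes from
$H^2(Z,\mu)$ for every $\beta\in H^2(W_0,\mu)[m]$.
\end{lem}

\begin{proof}
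Embed $\bar k$ in ${\bf C}$ and use integral singular homology, so that
$H^2(\,\cdot\,,\mu)=\Hom(H_2(\,\cdot\,),\mu)$. As $\mu$ is divisible, it is
enough to show that $h^*\beta$ kills the kernel $K$ of $H_2(W)\to H_2(Z)$.

The Serre spectral sequence filters $K$ by quotients of $H_2(G)$ and
$H_1(Z)\otimes H_1(G)$. The action $W\times G\to W$ is a map of $G$-bundles
over $W\to Z$, and $H_1(W)\to H_1(Z)$ is onto. Hence $K$ is the image of
$H_2(G)\oplus(H_1(W)\otimes H_1(G))$ under the action. Since $\pi_2(G)=0$ and
$\pi_1(G)$ is abelian, $H_2(G)$ is generated by Pontryagin products of classes
in $H_1(G)$. So $K$ is generated by the products $a\cdot b$ with
$a\in H_1(W)$ and $b\in H_1(G)$. Finally, $h_*(a\cdot b)=h_*(a)\cdot b$ is
divisible by $m$.
\end{proof}

\section{The descent formula}\label{three}

\begin{prop}\label{key}
Let $Y\to X$ be a torsor under a connected linear group $G$. Let $n\geq0$,
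and let $m_1,\dots,m_r$ be pairwise coprime. Suppose that $x\in X(\A)^\Br$
lies in $X(\A)^{m_i^j,n+1}$ for all $i$ and $j$. Then $x$ lifts to
$\bigcap_iY'(\A)^{m_i,n}$ for some twist $Y'$.
\end{prop}

\begin{proof}
By Lemma \ref{closed}, $x$ lifts to a point $z_i$ orthogonal to
$\Br(Z_i)\{m_i\}$ on a model $Z_i$ of $\ov X_{m_i,n+1}$. Every point of
$X(\A)^\Br$ lifts to a twist of $Y$ \cite[Thm.~1.1]{CDX}, so we may assume
that $x$ lifts to $y\in Y(\A)$. Put $Y_i=Y\times_XZ_i$, and apply Proposition
\ref{move} to the torsors $Y_i\to Z_i$ with $G_i=G$. After replacing $(Y,y)$
by $(Y^P,yg)$, each point $(y,z_i)$ is orthogonal to the $m_i$-primary
invariant classes on $Y_i$. In particular it is orthogonal to
$\Br_1(Y_i)\{m_i\}$.

Next we lift $(y,z_i)$ to a model of $\ov Y_{m_i,n+1}$. The sequence
$$\pi_1(\ov G)\to\pi_1(\ov Y)\to\pi_1(\ov X)\to1$$
is exact. The image $I$ of the first map is central, and $\pi_1(Y)$ acts on
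$I$ through the Galois action on $\pi_1(\ov G)$. The subgroup
$\pi_i=\pi_1(\ov Y)_{m_i,n+1}$ is normal in $\pi_1(Y)$ and maps onto
$\pi_1(\ov Z_i)$, so $\pi_1(\ov Y_i)=I\pi_i$. Thus $\ov Y_{m_i,n+1}\to\ov Y_i$
is a torsor under $B_i=I/(I\cap\pi_i)$, which is a finite $m_i$-primary
quotient of the $\Ga$-module $\pi_1(\ov G)$. Its class
$\lambda\in H^1(\ov Y_i,B_i)$ is $\Ga$-invariant. The group $\Br_\lambda(Y_i)$
is $m_i$-primary modulo constants. By Theorem \ref{HS} (a), the point
$(y,z_i)$ lifts to a point $w_i$ on a torsor $W_i\to Y_i$ of type $\lambda$.

Let $G_i\to G$ be the isogeny of connected $k$-groups defined by
$\pi_1(\ov G)\to B_i$. The group $\pi_1(\ov W_i\times\ov G_i)$ maps into
$\pi_i$. So the action of $G$ on $Y_i$ lifts to a unique morphism
$\ov W_i\times\ov G_i\to\ov W_i$ which is the identity on $\ov W_i\times1$.
By uniqueness it is an action and is defined over $k$. The kernel of
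$G_i\to G$ acts as the covering group of $\ov W_i\to\ov Y_i$. Therefore
$W_i\to Z_i$ is a $G_i$-torsor.

The fibre product $G'$ of the groups $G_i$ over $G$ is connected, and
$G'\to G_i$ has degree prime to $m_i$. Apply Proposition \ref{move} again, now
with $G'$, and twist $Y$ and all the $W_i$ by the resulting torsor. After this,
the points $w_i$ still lie over a common lift $y$ of $x$, and each $w_i$ is
orthogonal to the $m_i$-primary invariant classes on $W_i$.

The model $W_i$ of $\ov Y_{m_i,n+1}$ maps to a model $W_i^0$ of
$\ov Y_{m_i,n}$. Over $\bar k$ this map is equivariant, since the action of
$\ov G_i$ lifts to $\ov Y_{m_i,n}$ as above. Each element of
$\Br(W_i^0)[m_i]$ comes from $H^2(W_i^0,\mu_{m_i})$, and so it becomes
invariant on $W_i$ by Lemma \ref{top}. Hence the image of $w_i$ is orthogonal
to it, and $y\in Y(\A)^{m_i,n}$.
\end{proof}

A torsor $Y$ under a disconnected group need not be geometrically connected.
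In that case $Y(\A)^\sol$ denotes the union of the sets $U(\A)^\sol$ over the
geometrically integral connected components $U$ of $Y$.

\begin{theo}\label{descent}
Let $X$ be a variety over a number field $k$.

{\rm (a)} For every torsor $Y\to X$ under a connected linear group and every
$n\geq0$,
$$X(\A)^{\nil,n+1}\subset\bigcup_{Y'}f'(Y'(\A)^{\nil,n}).$$

{\rm (b)} For every torsor $Y\to X$ under a connected algebraic group $G$, not
necessarily linear,
$$X(\A)^{\nil}=\bigcup_{Y'}f'(Y'(\A)^{\nil}).$$

{\rm (c)} For every $k$-group $S$ of multiplicative type and every
$\lambda:\widehat S\to KD'(X)$,
$$X(\A)^{\sol}=\bigcup_{Y}f(Y(\A)^{\sol}),$$
where $Y$ runs over the torsors of extended type $\lambda$. If $S$ is a torus,
the same holds with $\nil$ in place of $\sol$.
\end{theo}

\begin{proof}
In (b) and (c) the inclusion $\supset$ holds by functoriality. Part (a)
follows from Lemma \ref{compact} and Proposition \ref{key}, applied with
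powers of distinct primes as the $m_i$. A second application of Lemma
\ref{compact} gives (b) for linear $G$. Taking $r=1$ and $m_1$ arbitrary, we
obtain in the same way the formula of (b) for linear $G$ with $\sol$ in place
of $\nil$.

\smallskip

Let us prove (c). The statement about tori follows from Theorem \ref{HS} (a)
and the linear case of (b). Let $x\in X(\A)^\sol$. By Theorem \ref{HS} (a)
there is a torsor $Y$ of extended type $\lambda$. Let $S^0$ be the identity
component of $S$. By Lemma \ref{finite}, $x$ lifts to $U(\A)^\sol$, where $U$
is a component of the twist of $Y/S^0$ by some $\tau\in H^1(k,S/S^0)$. On $U$
the class $\tau$ equals that of $Y/S^0$, so it lifts to $S$ there. By Theorem
\ref{HS} (b) the image of $\tau$ in $H^2(k,S^0)$ is zero. After twisting $Y$ we
may thus assume that $U\subset Y/S^0$. It remains to apply the connected case
to the restriction of the $S^0$-torsor $Y\to Y/S^0$ to $U$.

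\smallskip

Next we prove (b) when $G=A$ is an abelian variety. Let $x\in X(\A)^\nil$.
Rational maps from smooth varieties to $A$ are morphisms, so $H^1(X,A)$ embeds
in the torsion group $H^1(k(X),A)$. Thus $Y$ is induced by a torsor
$Z\subset Y$ under some $A[e]$. Write $Z$ as the fibre product over $X$ of
torsors $Z_p$ under $A[e]\{p\}$, with $Z_p=X$ if $p\nmid e$. By Lemma
\ref{finite} we may assume, after twisting, that for every $p$ the point $x$
lifts to $z_p\in U_p(\A)^{\{p\}}$ for a component $U_p$ of $Z_p$. Let
$y=(z_p)\in Z(\A)\subset Y(\A)$. We claim that $y\in Y(\A)^{\{p\}}$ for all $p$.

Let $B$ be the prime-to-$p$ part of $A[e]$, and put $Y_p=Y/B$. The image of
$y$ in $Y_p$ is $z_p\in Z_p(\A)\subset Y_p(\A)$, so it lies in
$Y_p(\A)^{\{p\}}$. Since $A$ is connected, $B$ acts trivially on
$H^*(\ov Y,\F_p)$, whence $H^*(\ov Y_p,\F_p)=H^*(\ov Y,\F_p)$. By d\'evissage
the same holds with coefficients in any locally constant sheaf of finite
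abelian $p$-groups on $\ov Y_p$ whose monodromy group is a $p$-group.

Let $m$ be a power of $p$, let $W$ be a model of $(\ov Y_p)_{m,n}$, and put
$W'=W\times_{Y_p}Y$. We have just seen that
$H^*(\ov W,\Z/m)=H^*(\ov W{}',\Z/m)$. Induction on $n$, using degrees $0$ and
$1$, shows that $W'$ is a model of $\ov Y_{m,n}$. The Hochschild--Serre
spectral sequence gives $H^2(W,\mu_m)=H^2(W',\mu_m)$. So if $w\in W(\A)$ lifts
$z_p$ and is orthogonal to $\Br(W)[m]$, then $(w,y)$ is orthogonal to
$\Br(W')[m]$. This proves the claim.

\smallskip

In general, $G$ is an extension of an abelian variety $A$ by a connected
linear group $L$. By the previous case, $x$ lifts to $U(\A)^\nil$, where $U$
is the twist of $Y/L$ by some $\tau\in H^1(k,A)$. We show that $\tau$ lifts
to $H^1(k,G)$, by the method of Demarche \cite{Dem1}. The lifts of $\tau$ form
a $k$-gerbe whose band has underlying group $\ov L$. Let $T$ be the maximal
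toric quotient of $L$. By Borovoi \cite[Prop.~6.5]{Bor}, such a gerbe is
neutral if it is neutral over every $k_v$ and its image in $H^2(k,T)$ is zero.

Now $\tau$ lifts to $G$ over $U$, hence over every $k_v$. The image of the
gerbe in $H^2(k,T)$ is the boundary of $\tau$ for the semi-abelian variety
$G/{\rm Ker}(L\to T)$. It vanishes on $U$, so it is zero by Theorem
\ref{HS}~(b). After twisting we may therefore assume that $U=Y/L$, and we apply
the linear case to $Y\to U$.
\end{proof}

\paragraph{Remark} Take $n=0$ in (a). Conditions on abelian covers of $X$
then suffice to lift a point to $Y'(\A)^\Br$. In particular, suppose that the
Brauer--Manin obstruction is the only obstruction to strong approximation on
each twist $Y'$, outside a given finite set of places. Then, outside this set,
$X(k)$ is dense in $X(\A)^{\nil,1}$.

\section{Iterated descent}\label{four}

Put $X(\A)_0=X(\A)^\Br$ and
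$$X(\A)_{n+1}=\bigcap_{Y}\bigcup_{Y'}f'(Y'(\A)_n),$$
where $Y$ runs over the $X$-torsors under all connected linear groups. The
trivial group shows that these sets decrease. For quasi-projective $X$, the
set $X(\A)_0$ is itself the descent set for connected linear groups
(see \cite{Har2}, \cite[Thm.~1.1]{CDX} and Gabber's theorem). So $X(\A)_n$ is
the result of $n+1$ such descents.

\begin{theo}\label{optimal}
{\rm (a)} Suppose that a subset $E(X)\subset X(\A)^\Br$ is given for every
variety $X$ over $k$, and that $E(X)\subset\bigcup_{Y'}f'(E(Y'))$ for every
torsor $Y\to X$ under a connected linear group. Then $E(X)\subset X(\A)^\nil$.

{\rm (b)} We have $X(\A)^{\nil,n}\subset X(\A)_n$ and
$\bigcap_nX(\A)_n=X(\A)^\nil$.
\end{theo}

To prove (a) we first kill all non-constant cohomology of degree $2$ in an
infinite tower of torsors. We then show that the pro-$p$ fundamental group of
the limit has a Galois section, and that its local sections are unique up to
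conjugacy.

\begin{lem}\label{tower}
Let $E$ be as in {\rm (a)} and let $x\in E(X)$. There are a tower
$\dots\to Y_1\to Y_0=X$ of torsors under connected linear groups and
compatible lifts $y_i\in E(Y_i)$ of $x$ such that, for $V=\varprojlim Y_i$ and
every finite $\Ga$-module $A$, all classes in $H^2(V,A)$ are constant.
\end{lem}

\begin{proof}
Cover $X$ by finitely many non-empty affine open sets. Their complements are
divisors $D_1,\dots,D_r$. Let $Y_1$ be the $\G_m^r$-torsor defined by the
sheaves $\O(D_j)$; it has no non-trivial twists. It is covered by affine open
sets which are non-vanishing loci of global functions, so it is quasi-affine.
All later terms of the tower will be quasi-affine too.

Let $U$ be a quasi-affine variety, $u\in E(U)$ and $e\in H^2(U,A)$. We show how
to make $e$ constant in two steps. Choose an exact sequence
$1\to A\to R\to T\to1$, where $R=R_{l/k}\G_m$ for an \'etale $k$-algebra $l$.
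By Gabber's theorem \cite[Thm.~4.2.1]{CTSk}, the image of $e$ in
$H^2(U,R)=\Br(U_l)$ is the class of a torsor under some $R_{l/k}{\rm PGL}_s$.
Lift $u$ to $u'\in E(U')$ for a twist $U'$ of this torsor. On $U'$ the image of
$e$ equals a constant class $b\in H^2(k,R)$.

The image of $b$ in $H^2(k,T)$ dies on $U'$, so it is zero by Theorem
\ref{HS} (b). Thus $b$ comes from some $e_0\in H^2(k,A)$, and $e-e_0$ is the
boundary of a $T$-torsor over $U'$. Lift $u'$ to $E(U'')$ for a twist $U''$ of
this torsor. Then $e$ is constant on $U''$.

There are countably many finite $\Ga$-modules $A$ up to isomorphism, and the
groups $H^2(U,A)$ are countable. By a diagonal enumeration we obtain a tower in
which each class on each term eventually becomes constant. The transition maps
are affine, so $H^2(V,A)=\varinjlim H^2(Y_i,A)$.
\end{proof}

Fix a prime $p$. Let $\De$ be the maximal pro-$p$ quotient of $\pi_1(\ov V)$,
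and let
$$1\to\De\to\Pi\to\Ga\to1$$
be the corresponding quotient of the fundamental exact sequence of $V$. The
points $y_i$ define $y_v\in V(k_v)$ for every $v$, and hence sections
$s_v:\Ga_v\to\Pi$.

\begin{prop}\label{section}
We have $H^2(\ov V,\F_p)=0$. The map $\Pi\to\Ga$ has a section, and for every
place $v$ any two sections over $\Ga_v$ are conjugate under $\De$.
\end{prop}

\begin{proof}
We use local duality and the Poitou--Tate theorems
\cite[Cor.~I.2.3, Thm.~I.4.10]{Mil}.

\smallskip

\emph{Step 1. The module $H=H^1(\ov V,\F_p)$.} Apply Lemma \ref{tower} to
induced modules. It shows that $H^2(V_l,\F_p)$ consists of constant classes for
every finite extension $l/k$. Hence $H^2(\ov V,\F_p)=0$. The group
$H^2(\De,\F_p)$ embeds in $H^2(\ov V,\F_p)$, so $\De$ is a free pro-$p$ group.
For a finite $\F_p[\Ga]$-module $A$ we get an exact sequence
$$H^2(k,A)\to H^2(V,A)\to H^1(k,H\otimes A)\to H^3(k,A)\to H^3(V,A).$$
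The first map is onto. The last map is injective, because $H^3(k,A)$ is
detected at the real places and $V$ has points there. So
$H^1(k,H\otimes A)=0$ for all $A$. This means that $H$ is an injective discrete
$\F_p[\Ga]$-module. In particular it is a direct summand of the coinduced
module $C(\Ga,H)$ of locally constant functions.

Let $(\De_d)_{d\geq1}$ be the Zassenhaus filtration of $\De$. Its intersection
is trivial, and $L_d=\De_d/\De_{d+1}$ is killed by $p$ and central in
$\De/\De_{d+1}$. So $L_d$ is a profinite $\Ga$-module. Below, $A$ runs over its
finite quotient modules, and
$\widehat L_d=\Hom(L_d,\mu_p)=\varinjlim\widehat A$. By the Appendix,
\begin{equation}\label{vanish}
H^i(D,\widehat L_d)=0\quad
\text{for $i\geq1$ and every torsion-free closed subgroup $D\subset\Ga$.}
\end{equation}

\emph{Step 2. Uniqueness.} Let $k'=k(\sqrt{-1})$. Its Galois group $\Ga'$ is
torsion free, and so is $\Ga_v$ for finite $v$. Let $D$ be $\Ga'$ or an open
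subgroup of such a $\Ga_v$. We claim that $H^i(D,L_d)=\varprojlim H^i(D,A)$
vanishes for $i=0,1$.

In the local case this group is dual to $H^{2-i}(D,\widehat L_d)=0$. Hence
$H^0(\Ga',L_d)=0$ and $H^1(\Ga',L_d)=\varprojlim\Sha^1(k',A)$. The last group is
dual to $\varinjlim\Sha^2(k',\widehat A)$, which vanishes by (\ref{vanish}).
This proves the claim. By induction on $d$, any two sections $D\to\Pi/\De_d$
are conjugate by a unique element of $\De/\De_d$. In the limit, any two
sections $D\to\Pi$ are conjugate by a unique element of $\De$.

\smallskip

\emph{Step 3. Existence over $k'$.} It is enough to lift a section
$s:\Ga'\to\Pi/\De_d$ to $\Pi/\De_{d+1}$. For each finite place $w$ of $k'$ our
adelic point gives a section $s_w:\Ga'_w\to\Pi$. By Step 2 we may conjugate
$s_w$ so that it lifts the restriction of $s$.

Let $\Pi_A$ be the quotient of $\Pi/\De_{d+1}$ by the kernel of $L_d\to A$. The
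obstructions to lifting $s$ to the groups $\Pi_A$ form an element of
$\varprojlim\Sha^2(k',A)$. This group is dual to
$\varinjlim\Sha^1(k',\widehat A)$, which vanishes by (\ref{vanish}). So for each
$A$ there is a lift $t:\Ga'\to\Pi_A$.

The differences between $t$ and the $s_w$ give classes $c_w\in H^1(k'_w,A)$.
Almost all of them are unramified. Indeed, choose an open normal subgroup
$O\subset\Pi_A$ with $O\cap A=1$. The quotient $\Pi_A/O$ comes from a finite
\'etale cover of some $Y_i$. Since $y_i$ is adelic, for almost all $w$ both
$s_w$ and $t$ send the inertia group into $O$, and hence they agree on it.

Thus $(c_w)$ defines a character of $H^1(k',\widehat A)$. It does not depend on
$t$, and it is compatible with change of $A$. So it factors through
$H^1(k',\widehat L_d)=0$. By the Poitou--Tate sequence we can choose $t$ so that
all $c_w$ vanish. Such lifts $t$ form a non-empty finite set, because $A$ and
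$\Sha^1(k',A)$ are finite. The inverse limit of these sets over $A$ is non-empty,
and this gives the required lift of $s$.

\smallskip

\emph{Step 4. Existence over $k$.} Let $s':\Ga'\to\Pi$ be a section, and let
${\cal N}$ be the normaliser of $s'(\Ga')$ in $\Pi$. Since $\Ga'$ is normal in
$\Ga$, every conjugate of $s'(\Ga')$ is the image of a section over $\Ga'$. By
Step 2 we have $\Pi=\De{\cal N}$ and $\De\cap{\cal N}=1$. So ${\cal N}\to\Ga$ is
an isomorphism.

\smallskip

\emph{Step 5. Real places.} It remains to compare two sections $t$, $t'$ over
$D=\Ga_v\simeq\Z/2$. Let $\Pi_D$ be the inverse image of $D$. For odd $p$ we
apply Sylow's theorem. For $p=2$ we use a standard fixed point argument.

By Step 1 we have $H^1(D,H)=0$ and $\De$ is free, so
$H^2(D,\F_2)\to H^2(\Pi_D,\F_2)$ is onto. Hence restriction to $t(D)$ is
injective on $H^2(\Pi_D,\F_2)$. In degree $1$ it is onto. Since $\Pi_D$ is a
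pro-$2$ group, induction on the length shows that
$H^2(\Pi_D,M)\to H^2(t(D),M)$ is injective for every finite
$\F_2[\Pi_D]$-module $M$.

Take $M=\F_2[\Pi_D/O]$, where $O$ is an open subgroup containing $t'(D)$. Then
$H^2(\Pi_D,M)=H^2(O,\F_2)\neq0$, since $O\to D$ splits. So $H^2(t(D),M)\neq0$,
which means that $t(D)$ has a fixed point in $\Pi_D/O$. By compactness, $t(D)$
and $t'(D)$ are conjugate under $\Pi_D$, and therefore under $\De$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
(a) Let $x\in E(X)$, let $m$ be a power of $p$, and keep the above notation. A
section of $\Pi\to\Ga$ defines a pro-\'etale cover $\widetilde V\to V$ such that
$\widetilde V_{\bar k}$ is the maximal pro-$p$ cover of $\ov V$. Over $\Ga_v$ the
section is conjugate to $s_v$, so $y_v$ lifts to
$\tilde y_v\in\widetilde V(k_v)$.

We have $H^1(\widetilde V_{\bar k},\F_p)=0$. The vanishing of $H^2(\ov V,\F_p)$
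passes by d\'evissage to all Galois $p$-covers, so
$H^2(\widetilde V_{\bar k},\F_p)=0$ as well. Hence all classes in
$H^2(\widetilde V,\mu_m)$ are constant.

For every $n$ the section induces a model $Z$ of $\ov X_{m,n}$ through which
$\widetilde V\to X$ factors. The images of the $\tilde y_v$ form a lift $z$ of
$x$, which is adelic because $Z\to X$ is finite. Every class in $\Br(Z)[m]$
becomes constant on $\widetilde V$, so it is orthogonal to $z$ by the
reciprocity law. Thus $x\in X(\A)^{m,n}$.

(b) The first inclusion follows from Theorem \ref{descent} (a) by induction.
The sets $X(\A)_n$ are admissible, by induction using Lemma \ref{compact} and
lifting of paths. Lemma \ref{compact} then shows that $E(X)=\bigcap_nX(\A)_n$
satisfies the hypothesis of (a).
\end{proof}

\paragraph{Remarks} 1. The set $X(\A)^\sol$ is optimal for groups of
multiplicative type, for a simpler reason. By Theorem \ref{HS}, if
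$X(\A)^\Br\neq\emptyset$, then $\ov X_{m,1}$ has a model which is a torsor under
a finite commutative group. Suppose that the sets $E(X)\subset X(\A)^\Br$
satisfy descent for such torsors. Descending $n$ times, we find
$E(X)\subset X(\A)^{m,n}$.

2. The proof of Theorem \ref{optimal} uses projective linear groups as well as
tori, and we do not claim that $X(\A)^\nil$ is optimal for tori alone. Nor do we
determine the individual sets $X(\A)_n$ for $n\geq1$.

\section{Examples: cones and long towers}\label{five}

We combine the construction of Godeaux and Serre \cite{Ser} with a class coming
from a central subgroup of a commutator subgroup. The latter idea was used by
Harari \cite{Har1} and Demarche \cite{Dem3} to obstruct approximation. For a
character $\psi$ and a unit $a$ we write $(\psi,a)$ for the class of the cyclic
algebra.

\begin{prop}\label{construct}
Let $C\subset N\subset F$ be finite groups. Suppose that $C\simeq\Z/2$ is
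central in $F$, that $C\subset[N,N]$, and that $H^2(N,\Q/\Z)=0$. Let
$\zeta\in k^*$ be a non-square. Then there are a projective threefold $X$, an
$F$-torsor $\widetilde X\to X$ with $\widetilde X$ geometrically simply
connected, and a finite set of places $\Omega$, with the following properties.

{\rm (i)} $\Omega$ contains the archimedean places and those at which $2\zeta$
is not a unit. No non-trivial Galois extension of $k$ of degree at most $|F|$
is unramified outside $\Omega$ and totally split in $\Omega$.

{\rm (ii)} For every $(x_v)\in X(\A)$, the homomorphisms $\theta_v:\Ga_v\to F$
defined by the fibres of $\widetilde X$ are unramified for $v\notin\Omega$ and
take values in $C$ for $v\in\Omega$. Moreover,
$\sum_{v\in\Omega}\inv_v(\theta_v,\zeta)=1/2$.

{\rm (iii)} No twist of $\widetilde X$ has an adelic point, but
$(\widetilde X/N)(\A)^\Br\neq\emptyset$.
\end{prop}

\begin{proof}
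Fix a finite place $v_0$ at which $\zeta$ is not a square. We first construct a
finite \'etale $k$-scheme $\Xi$ with points over every $k_v$, and a class
$\xi\in H^1(\Xi,\Z/2)$, such that for all $u\in\Xi(k_v)$
\begin{equation}\label{xi}
\inv_v(\xi(u),\zeta)=1/2\ \text{ if }v=v_0,\qquad
\inv_v(\xi(u),\zeta)=0\ \text{ if }v\neq v_0.
\end{equation}
Choose $b,c\in k^*$ independent modulo squares in $k_{v_0}$. At almost every
place one of $b$, $c$, $bc$ is a square. Choose $d\in k^*$ to be a non-square at
$v_0$ and a square at the other exceptional places. Take the four quadratic
fields defined by $b$, $c$, $bc$, $d$ as components of $\Xi$, with $\xi=0$. They
provide points at all places except $v_0$.

The last component is a cubic field $K$ with
$K\otimes k_{v_0}=k_{v_0}\times K_0$, where $K_0$ is a field not containing
$\sqrt\zeta$. The quaternion algebra over $K$ ramified exactly at the two places
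above $v_0$ is split by $K(\sqrt\zeta)$. So it has the form $(\xi,\zeta)$, and
(\ref{xi}) holds.

\smallskip

Let $\P$ be the projective space of the sum of two copies of the regular
representation of $F$. As $N$ is non-abelian, $|F|\geq6$. So the locus where $F$
does not act freely has codimension at least $6$. Let $Q=\P/F$, and let
$Q^0\subset Q$ be the image of the free locus. By Hilbert's Theorem 90, the twist
of $\P$ by $\xi$ over each component of $\Xi$ is a projective space. General
$k$-points of the Weil restrictions of these spaces give a closed embedding
$\Xi\subset Q^0$ along which the $F$-torsor is induced by $\xi\in H^1(\Xi,C)$.

Embed $Q$ in a projective space. By Bertini's theorem, general hypersurfaces of
large degree through $\Xi$ cut out a smooth projective fourfold $X_0\subset Q^0$.
Choose $\Omega\ni v_0$ such that the fibres of the torsor over $X_0(k_v)$ are
unramified for $v\notin\Omega$. There are only finitely many everywhere
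unramified extensions of bounded degree, so we can enlarge $\Omega$ to achieve
(i).

Let $h_1,\dots,h_r$ be forms of the same large degree whose common zero set on
$X_0$ is $\Xi$. Choose a form $\Phi$ over $k$ of degree $2r$ in $r$ variables
which is anisotropic at the non-complex places of $\Omega$. Locally one can take
the restriction of a norm form, or a sum of $2r$-th powers, and anisotropy is an
open condition. At these places the zero set of $\Phi(h_1,\dots,h_r)$ in
$X_0(k_v)$ is $\Xi(k_v)$.

By Bertini's theorem and weak approximation, there is a form $h$ vanishing on
$\Xi$, close to $\Phi(h_1,\dots,h_r)$ at the places of $\Omega$, whose zero locus
$X\subset X_0$ is smooth. The space $X_0(k_v)$ is compact and the class of the
fibre is locally constant. So for $v\in\Omega$ every point of $X(k_v)$ has the
same class as a point of $\Xi(k_v)$. Now (ii) follows from (\ref{xi}).

The inverse image $\widetilde X\subset\P$ of $X$ is a smooth complete
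intersection of dimension $3$. By the Lefschetz theorems, over $\bar k$ it is
simply connected, with Picard group $\Z$ and trivial Brauer group.

\smallskip

Suppose that the twist of $\widetilde X$ by $\theta:\Ga\to F$ has an adelic
point. By (i) and (ii), $\theta$ is trivial modulo $C$. By (ii) the invariants of
$(\theta,\zeta)\in\Br(k)$ then add up to $1/2$, which is impossible.

Finally, put $X_N=\widetilde X/N$ and $X_C=\widetilde X/C$. We have
$H^2(N,\bar k^*)=0$ and $H^1(N,\Z)=0$. The Hochschild--Serre spectral sequence
gives $\Br(\ov X_N)=0$, and shows that $\Pic(\ov X_N)$ is an extension of $\Z$ by
$\widehat N=\Hom(N,\bar k^*)$. So $H^1(k,\widehat N)\to H^1(k,\Pic(\ov X_N))$ is
onto. The map $\widehat N\to\Pic(\ov X_C)$ is zero, since $C\subset[N,N]$. Hence
every element of $\Br(X_N)$ becomes constant on $X_C$. But $\Xi$ lifts to $X_C$,
so $X_C(\A)\neq\emptyset$. This proves (iii).
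\end{proof}

\begin{theo}\label{examples}
Let $k$ be any number field.

{\rm (a)} There is a smooth threefold $X\subset\P^r_k$, closed in $\P^r_k$, with
$X(\A)^\Br\neq\emptyset$, whose punctured affine cone $Y$ has
$Y(\A)^\Br=\emptyset$. In particular $(\ref{hope})$ fails for $\G_m$-torsors.

{\rm (b)} For every $n$ there is a projective threefold $X$ with
$X(\A)_n\neq\emptyset$ and $X(\A)^\nil=\emptyset$. Hence for every $n$ the
inclusion $X(\A)_{n+1}\subset X(\A)_n$ is strict for some variety $X$.

{\rm (c)} There is a projective threefold $X$ with $X(\A)^\sol\neq\emptyset$
whose \'etale Brauer--Manin set is empty.
\end{theo}

\begin{proof}
Let $\zeta$ generate the group of roots of unity of $2$-power order in $k$, and
let $q$ be its order. Then $\zeta$ is not a square. Put
$$N=\langle s,t\mid tst^{-1}=s^{1+q},\ t^2=s^q\rangle.$$
The element $t^2=s^q$ is central, which gives $s^{q^2}=s^{2q+q^2}=1$. So
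$s^{2q}=1$, and $N$ is the extension of $\Z/2$ by $\langle s\rangle=\Z/2q$ with
these relations. Its commutator subgroup $C=\langle s^q\rangle$ is central of
order $2$. A finite group with as many relations as generators has trivial Schur
multiplier, so $H^2(N,\Q/\Z)=0$.

\smallskip

(a) Apply Proposition \ref{construct} with $F=N$. Then $X(\A)^\Br\neq\emptyset$.
Let $\chi\in H^1(X,\Z/2)$ be the class of the double cover
$Z=\widetilde X/\langle s\rangle$. Let $\psi\in H^1(Z,\Z/2q)$ be the class of
$\widetilde X$, and put $\beta=(\psi,\zeta)\in\Br(Z)$. Then
$t^*\beta=(\psi,\zeta^{1+q})=\beta$.

We have $H^3(\Z/2,k(Z)^*)=H^1(\Z/2,k(Z)^*)=0$, so $\beta$ is the pull-back of
some $\gamma\in\Br(k(X))$. Since $Z\to X$ is \'etale and $\beta$ is unramified,
each non-zero residue of $\gamma$ is the restriction of $\chi$. Let $D$ be the
sum of the prime divisors at which $\gamma$ ramifies. Choose a divisor $D'$ such
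that $D+2D'$ is very ample, and let $f:Y\to X$ be the corresponding punctured
cone. There is a function $h\in k(Y)^*$ with divisor $f^*(D+2D')$. The class
$$\alpha=f^*\gamma+(\chi,h)$$
has no residues on $Y$, so $\alpha\in\Br(Y)$ by purity. On $Y\times_XZ$ it
coincides with $\beta$.

Suppose that $y\in Y(\A)^\Br$, and put $x=f(y)$. By Theorem \ref{HS} (a) the
family $(\chi(x_v))$ comes from $H^1(k,\Z/2)$. By Proposition \ref{construct}
(i) and (ii) it is zero. So $x$ lifts to $z\in Z(\A)$, and
$\langle y,\alpha\rangle=\langle z,\beta\rangle$. For $v\notin\Omega$ the
character $\psi(z_v)$ is unramified, so $\beta(z_v)=0$. For $v\in\Omega$ we have
$\psi(z_v)=\theta_v$, because $C$ is central. Thus $\langle y,\alpha\rangle=1/2$,
a contradiction. By Hilbert's Theorem 90, $Y$ has no other twists.

\smallskip

(b) Put $N_0=N$, and let $N_{j+1}$ be the wreath product of $N_j$ with the cyclic
group of order $|N_j|$. The diagonal copy of $N_j$ dies in the abelianisation of
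$N_{j+1}$. So $F=N_n$ is a $2$-group in which $C$ is central and whose $n$-th
derived subgroup contains $N$. Let $X$ be given by Proposition \ref{construct}.

For every $m$ the quotient $\widetilde X/F_{m,n}$ is a model of $\ov X_{m,n}$,
and $\widetilde X/N$ maps to it. Hence $X(\A)^{\nil,n}\neq\emptyset$, and so
$X(\A)_n\neq\emptyset$. For large $j$ we have $F_{2,j}=1$, so the models of
$\ov X_{2,j}$ are the twists of $\widetilde X$. Hence $X(\A)^\nil=\emptyset$.

If $X(\A)_{n+1}=X(\A)_n$ held for all varieties, all later terms would equal
$X(\A)_n$ as well. Theorem \ref{optimal} (b) would then give
$X(\A)_n=X(\A)^\nil$, contrary to this example.

\smallskip

(c) Take $F={\rm SL}_2(\F_5)$, with a quaternion subgroup of order $8$ as $N$ and
$C=\{\pm1\}$. Since $F$ is perfect, all the covers $\ov X_{m,n}$ are trivial and
$X(\A)^\sol=X(\A)^\Br$. Now use Proposition \ref{construct} (iii).
\end{proof}

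\section*{Appendix}

Here we prove (\ref{vanish}). The notation $\De_d$, $L_d$, $\widehat L_d$ is that
of Proposition \ref{section}.

\begin{applem}
Let $1\to\De\to\Pi\to\Ga\to1$ be an extension with $\De$ a free pro-$p$ group.
Suppose that $H=\Hom(\De,\F_p)$ is a direct summand of a coinduced
$\F_p[\Ga]$-module. Then $H^i(D,\widehat L_d)=0$ for all $i,d\geq1$ and every
torsion-free closed subgroup $D\subset\Ga$.
\end{applem}

\begin{proof}
For a finite-dimensional $\F_p$-vector space $U$, let $\Psi(U)$ be the dual of the
degree $d$ part of the free restricted Lie algebra on $U^*$. Extend the functor
$\Psi$ to all vector spaces by direct limits. The graded restricted Lie algebra of
the Zassenhaus filtration of a finitely generated free pro-$p$ group is free on its
part of degree $1$ \cite{Laz}. Passing to the limit, we get an isomorphism of
$\Ga$-modules $\widehat L_d=\Psi(H)\otimes\mu_p$.

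A coinduced module remains coinduced on restriction to $D$, and functors preserve
retracts. So we may replace $H$ by $C(D,U)$ for a vector space $U$. The group to be
computed is then
$$\varinjlim_O\,H^i(D/O,M_O),\qquad M_O=\Psi(C(D/O,U))\otimes\mu_p,$$
where $O$ runs over the open normal subgroups of $D$ that act trivially on $\mu_p$.

The decomposition $C(D/O,U)=\bigoplus_{D/O}U$ grades $M_O$ by multidegrees, that is,
by functions $D/O\to\Z_{\geq0}$ with sum $d$. The stabiliser of a multidegree acts
freely on its support, so it has order at most $d$. Thus $M_O$ is a direct sum of
modules induced from subgroups of order at most $d$. By Shapiro's lemma, a class in
$H^i(D/O,M_O)$ is zero if its restrictions to all such subgroups are zero.

Fix $O$. Since $D$ is torsion free and $D\setminus O$ is compact, there is an
$O'\subset O$ such that $g^{d!}\in O'$ implies $g\in O$. Every subgroup of $D/O'$ of
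order at most $d$ then has trivial image in $D/O$. So the transition map
$H^i(D/O,M_O)\to H^i(D/O',M_{O'})$ is zero for $i\geq1$.
\end{proof}

\end{document}
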